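\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}

\title{Generic singularities of the Yang-Mills flow and F-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the first singular time of the Yang-Mills flow on a closed manifold, for a generic initial connection and any compact structure group. In dimension five, suppose that the singularity is of Type-I, or that all Gaussian densities are below that of an instanton. We prove that there is then exactly one singular point, and that it is modelled on a unique, F-stable shrinking soliton. In every dimension, a generic Type-I flow has at most one singular point with a unique tangent flow, and the model there is an F-stable soliton times a Euclidean factor. We also bound the total Morse index of the singularities in generic families of flows.
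\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that F-stability selects the singularity models of a generic Yang-Mills flow. Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq5$, and let $E$ be a vector bundle over $M$ with compact structure group $G\subset SO(r)$. Let $\cA$ be the space of smooth connections on $E$, with the $C^\infty$ topology. For $a\in\cA$ we write $A_a(t)$, $0\le t<T=T(a)$, for the maximal solution of
\begin{equation}\label{flow}
\partial_tA=J:=-d_A^*F,\qquad A(0)=a.
\end{equation}
If $T<\infty$, the curvature $F$ is unbounded. A point $p$ is \emph{singular} if $F$ is unbounded in every neighbourhood of $p$. The flow is of \emph{Type-I} if $(T-t)|F|$ is bounded on $M\times[0,T)$, and of Type-II otherwise.

Weinkove \cite{W} proved that the rescalings of a Type-I flow at a singular point subconverge to the flow generated by a non-flat \emph{homothetically shrinking soliton}. This is a connection $\Sigma$ over $\R^n$ with
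$$d_\Sigma^*F+\tfrac12 i_yF=0.$$
We call such a limit a \emph{tangent soliton} at $p$. Solitons are the critical points of $\cF=\cF_{0,1}$, where
$$\cF_{y_0,t_0}(A)=t_0^2\int_{\R^n}|F|^2(4\pi t_0)^{-\frac n2}e^{-\frac{|y-y_0|^2}{4t_0}}dy,\qquad |F|^2=\sum_{i<j}\operatorname{tr}(F_{ij}^TF_{ij}).$$
The entropy $\lambda(A)$ is the supremum of $\cF_{y_0,t_0}(A)$ over $(y_0,t_0)$.

Following Colding and Minicozzi \cite{CM}, Chen and Zhang \cite{CZ} and Kelleher and Streets \cite{KS} called a soliton \emph{F-stable} if, for every compactly supported variation, the second variation of $\cF_{y_0,t_0}$ can be made non-negative by moving $(y_0,t_0)$. The second variation is governed by
$$L\theta=-\big[d_\Sigma^*d_\Sigma\theta+\cR(\theta)+i_{\frac y2}d_\Sigma\theta\big],\qquad \cR(\theta)_j=[F_{ij},\theta_i].$$
As in \cite{CZ}, $\theta$ has eigenvalue $\lambda$ if $L\theta=-\lambda\theta$. We write $\ind\Sigma$ for the number of negative eigenvalues, counted with multiplicity. A non-flat soliton has $\ind\Sigma\geq n+1$, and equality forces it to be an F-stable soliton times a Euclidean factor (Lemma \ref{index}).

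The motivation for these notions is the expectation that unstable solitons do not arise from generic initial data. It is proved in \cite{CZ,KS} that an F-unstable soliton which does not descend to a lower dimension can be perturbed so as to lower its entropy. That is a perturbation of the model. It does not tell us what happens when the initial connection on $M$ is perturbed.

Our first theorem answers this question in the lowest dimension in which singularities form. A property is \emph{generic} if it holds on a countable intersection of open dense sets. The \emph{Gaussian density} at $p$ is
$$\Theta(p)=\lim_{t\to T}\,(T-t)^2\int_M|F|^2\,(4\pi(T-t))^{-\frac n2}e^{-\frac{d(x,p)^2}{4(T-t)}}dx.$$
In our normalization, the product of a line with the basic instanton, with group $SU(2)\subset SO(4)$, has entropy $1$.

\begin{theorem}\label{five}
Let $n=5$. For generic $a\in\cA$ the following holds. Suppose that $T(a)<\infty$, and that the flow is of Type-I or $\Theta(p)<1$ for all $p\in M$. Then the flow is of Type-I and has exactly one singular point. The tangent soliton at this point is unique up to gauge, and it is F-stable.
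\end{theorem}

In higher dimensions uniqueness of tangent solitons is not known in general. We need only the following consequence of uniqueness.

\begin{definition}
A singular point $p$ of a Type-I flow is \emph{tame} if all tangent solitons at $p$ have the same negative eigenvalues, with the same multiplicities. Their common index is denoted by $\ind(p)$. The point is \emph{conical} if $|F|(x,t)\le C(d(x,p)^2+T-t)^{-1}$ for $x$ near $p$.
\end{definition}

A point is tame if its tangent soliton is unique up to rotations and gauge. Conical points are tame by Proposition \ref{unique}.

\begin{theorem}\label{all}
Let $n\geq5$. For generic $a\in\cA$, if the flow is of Type-I, then at most one singular point is tame. Every tangent soliton at such a point is the pull-back of an F-stable soliton under an orthogonal projection $\R^n\to\R^m$, $5\le m\le n$, and its holonomy algebra is simple.
\end{theorem}

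This is the case $j=0$ of an index bound for families.

\begin{theorem}\label{families}
Let $j\geq0$. A generic smooth map $\gamma:[0,1]^j\to\cA$ has the following property. If the flow from some $\gamma(s)$ is of Type-I, and $p_1,\dots,p_l$ are distinct tame singular points of it, then
$$\sum_{\alpha=1}^l\big(\ind(p_\alpha)-n\big)\le j+1.$$
Moreover, there is a Gaussian random $1$-form $\theta$ such that, for every $\gamma$, the map $\gamma+\theta$ has this property almost surely.
\end{theorem}

In Theorems \ref{all} and \ref{families} the solitons may be cylindrical, reducible or degenerate, and nothing is assumed about their ends. We do not treat Type-II singularities or non-tame points, and we do not classify the F-stable solitons.

Earlier dynamical results for the Yang-Mills flow concern the equivariant solitons of Gastel \cite{Ga} and Weinkove \cite{W}, for $5\le n\le9$. Weinkove's explicit soliton is stable under equivariant perturbations \cite{DS,GS}, and Kim and Lee \cite{KL} constructed non-equivariant flows converging to it. Greilhuber and Wallauch \cite{GW} recently showed that for $n=5$ it has index six, so it is one of the models allowed by Theorem \ref{five}.

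For the mean curvature flow of hypersurfaces, unstable shrinkers were perturbed away by Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS} and by Sun and Xue \cite{SX1,SX2}. See \cite{SX3,DHS} for the generic behaviour of cylindrical singularities, and \cite{Gh} for a Fredholm approach to the codimension of conical ones. The arguments of \cite{CCMS,SX1,SX2} use one-sided perturbations and the positivity of the first eigenfunction. Neither is available for connections, and \eqref{flow} is only weakly parabolic.

Our main step is Proposition \ref{growth}. It says that two nearby Type-I flows with nearly equal densities separate more slowly than any unstable mode grows. We prove it by a blowup argument in the manner of Simon \cite{S}, but without fixing a gauge. We estimate the differences of $A$, $F$ and $J$ together, in the spirit of Kotschwar \cite{Ko}, using weighted supremum norms in which the gauge directions do not grow. On the other hand, every unstable mode can be excited from the initial time. This follows from backward uniqueness, as is usual in transversality arguments for parabolic equations, see for instance \cite{JR}. A dimension count then finishes the proof. The uniqueness statement needed for Theorem \ref{five} follows the strategy of Simon \cite{S} and of Chodosh and Schulze \cite{CS}.

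The paper is organized as follows. Section 2 contains background, and Section 3 a Liouville theorem for the linearized flow. In Section 4 we compare two Type-I flows. Theorems \ref{all} and \ref{families} are proved in Section 5. Section 6 treats conical points, and Theorem \ref{five} is proved in Section 7.

\section{Preliminaries}

We write $\Omega^1$ for the space of smooth $1$-forms with values in the adjoint bundle, and $Q_r(x,t)=B_r(x)\times(t-r^2,t]$. On compact subintervals of $[0,T(a))$, the solution $A_a$ depends continuously on $a$ in $C^\infty$, and smoothly on finitely many parameters. These are standard consequences of DeTurck's trick, see \cite{DK,Fe}. Since $d_A^*J=0$, the Weitzenb\"ock formula gives
\begin{equation}\label{evol}
\partial_tF=\Delta_AF+F*F+Rm*F,\qquad \partial_tJ=\Delta_AJ+F*J+Rm*J.
\end{equation}
We use the \emph{derivative estimates} of \cite{W}: if $r\le r_0$ and $|F|\le\Lambda r^{-2}$ on $Q_r(x,t)$, then $|\nabla^jF|(x,t)\le C_j(\Lambda)r^{-2-j}$. In normal coordinates, the \emph{radial gauge} $i_yA=0$ is unique up to a constant element of $G$, and in it
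\begin{equation}\label{radial}
A_j(y)=\int_0^1s\,y^iF_{ij}(sy)\,ds.
\end{equation}
So bounds on all $\nabla^jF$ bound all derivatives of $A$ in this gauge. By \eqref{flow} the bounds persist for nearby times.

We next recall the monotonicity formula \cite{ChS,H}. Fix a smooth function $f$ on $M\times M$ which equals $d^2$ near the diagonal and is positive elsewhere. For a center $(x,t_0)$ and a time $t=t_0-\sigma^2\in[0,T)$, put $\tau=-\log\sigma^2$ and $H=(4\pi\sigma^2)^{-n/2}e^{-f(x,\cdot)/4\sigma^2}$. Define
$$\Phi_{x,t_0}(\sigma)=\sigma^4\int_M|F|^2H,\qquad D_{x,t_0}(\sigma)=\sigma^6\int_M|J+i_{\nabla\log H}F|^2H,$$
where $F$ and $J$ are taken at time $t$. We call $\Phi_{x,t_0}(\sigma)$ a \emph{Gaussian integral}. Integration by parts gives
$$\frac d{dt}\int|F|^2H=-2\sigma^{-6}D+\int|F|^2(\partial_t+\Delta)H-2\int H\,\nabla_i\nabla_k\log H\,\langle F_{ij},F_{kj}\rangle .$$
Near $x$ we have $\nabla^2f=2g+O(f)$ and $|\nabla f|^2=4f$. Splitting $M$ into $\{f\le\sigma\}$ and $\{f>\sigma\}$, we find $d\Phi/d\tau\le-2D+C\sigma(\Phi+1)$. Hence, for $t_0\geq T/2$ and $\sigma\le r_0$,
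\begin{equation}\label{mono}
\Phi\le C,\qquad \frac{d\Phi}{d\tau}\le-2D+C\sigma .
\end{equation}
Here $C$ and $r_0$ depend only on $(M,g)$, an upper bound for the initial energy, and a lower bound for $T$. In particular $\Theta(x)=\lim_{\sigma\to0}\Phi_{x,T}(\sigma)$ exists, and
\begin{equation}\label{morrey}
\int_{B_r(x)}|F|^2(t)\le Cr^{n-4}\qquad(t\geq T/2).
\end{equation}
By \eqref{morrey} the tails of Gaussian integrals are uniformly small. These integrals therefore converge under local smooth convergence of rescalings.

\begin{lemma}\label{epsreg}
There are $\eps_0,C>0$ with the following property. If $r\le r_0$, and $\Phi_{x',t'}(\sigma)\le\eps_0$ for all $(x',t')\in Q_r(x,t)$ and $\sigma\le r$, then $|F|\le Cr^{-2}$ on $Q_{r/2}(x,t)$.
\end{lemma}

\begin{proof}
Otherwise, for $C$ large, the usual point selection gives $(x',t')$ such that $q=|F|(x',t')$ satisfies $|F|\le4q$ on $Q_{q^{-1/2}}(x',t')\subset Q_r(x,t)$. By the derivative estimates and \eqref{evol}, we have $|F|\geq q/2$ on $Q_{2cq^{-1/2}}(x',t')$ for a fixed $c>0$. So $\Phi_{x',t'}(cq^{-1/2})$ has a fixed positive lower bound.
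\end{proof}

The \emph{rescaling} of the flow about $(p,T)$ by $\sigma_i$ is $\sigma_iA_j(\sigma_iy,T+\sigma_i^2s)\,dy^j$, written in normal coordinates at $p$ and in a radial gauge for $A(T-\sigma_i^2)$. For a Type-I flow and $\sigma_i\to0$, a subsequence converges smoothly on compact subsets of $\R^n\times(-\infty,0)$ to
$$\Sigma(y,s)=|s|^{-1/2}\Sigma(|s|^{-1/2}y).$$
Here $\Sigma$ is a soliton in radial gauge, and all covariant derivatives of its curvature are bounded. It is non-flat if $p$ is singular \cite{W}.

\section{The operator $L$ and a Liouville theorem}

In this section $\Sigma$ is a soliton in radial gauge, with $\nabla^jF$ bounded for all $j\geq0$. We write $d=d_\Sigma$ and $\Gamma(y)=(4\pi)^{-n/2}e^{-|y|^2/4}$. The inner product $(\cdot,\cdot)$, its norm $\|\cdot\|$, and the spaces $L^2$ and $H^1$ refer to the measure $\Gamma\,dy$. The adjoint of $d$ is $\delta=d^*+i_{y/2}$, and $L=-\delta d-\cR$.

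For a section $\xi$ we have $\delta dd\xi=[\delta F,\xi]-\cR(d\xi)$. Since $\delta F=0$, we get
\begin{equation}\label{Ld}
Ld=0,\qquad \delta L=0.
\end{equation}
The Weitzenb\"ock formula reads
$$\cL:=L-d\delta=\Delta-\tfrac12\nabla_y-\tfrac12-2\cR .$$
This operator is essentially self-adjoint on $C_0^\infty$. Its resolvent is compact, because $\||y|\theta\|\le C(\|\nabla\theta\|+\|\theta\|)$. The same is true of $\delta d$ acting on sections.

Let $\cH=\{\theta\in L^2:\delta\theta=0\}$. The differentials of the eigensections of $\delta d$ span $\cH^\perp$, and by \eqref{Ld} they are eigenfields of $\cL$. Hence $\cH$ is invariant under $\cL$. It has an orthonormal basis of smooth fields $\varphi_j\in H^1$ with
$$L\varphi_j=-\lambda_j\varphi_j,\qquad\delta\varphi_j=0,\qquad\lambda_j\to\infty.$$
By \eqref{Ld}, every eigenfield of $L$ with non-zero eigenvalue lies in $\cH$. So $\ind\Sigma$ is the number of negative $\lambda_j$.

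We use three facts from \cite{CZ}.
\begin{itemize}
\item We have $LJ=J$ and $L(i_VF)=\frac12i_VF$ for $V\in\R^n$. The soliton is F-stable if and only if these fields span all eigenfields with negative eigenvalue.
\item If $i_VF=0$ for some $V\ne0$, then $\Sigma$ is pulled back from a soliton on $V^\perp$.
\item We have
\begin{equation}\label{poho}
\int|y|^2|F|^2\Gamma=2(n-4)\int|F|^2\Gamma ,
\end{equation}
so solitons in dimensions at most four are flat.
\end{itemize}
The proofs of the last two facts apply to any smooth soliton whose energy grows polynomially.

\begin{lemma}\label{index}
If $\Sigma$ is not flat, then $\ind\Sigma\geq n+1$. If equality holds, then $\Sigma$ is the pull-back of an F-stable soliton on some $\R^m$, $m\geq5$, and its holonomy algebra is simple.
\end{lemma}

\begin{proof}
After a rotation, $\Sigma$ is pulled back from a soliton $\Sigma'$ on $\R^m$ with $i_VF\neq0$ for all non-zero $V\in\R^m$. By \eqref{poho}, $m\geq5$. By \eqref{radial}, $J=\frac12i_yF\ne0$. Eigenfields of $\Sigma'$ pull back to eigenfields of $\Sigma$. For $b>m$ we have $\delta(y^bJ)=0$ and $\cL(y^bJ)=\frac12y^bJ$, and the fields $y^bJ$ are orthogonal to all pull-backs. Thus
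$$\ind\Sigma\geq\ind\Sigma'+n-m\geq n+1.$$
In the case of equality $\ind\Sigma'=m+1$, so $\Sigma'$ is F-stable, and the eigenvalue $-1$ is simple.

By \eqref{radial}, $\Sigma$ takes values in its holonomy algebra, which is the sum of its center and of simple ideals. Each component of $\Sigma$ is a non-flat soliton, and the corresponding component of $J$ has eigenvalue $-1$. So there is only one component. It is not central, because then $\cR$ would vanish on it and $-L$ would be non-negative there.
\end{proof}

The linearization of \eqref{flow} is
\begin{equation}\label{lin}
\partial_tv=-d_A^*d_Av-\cR(v).
\end{equation}
Let $v$ solve it along $\Sigma(y,s)$, and put $u(y,\tau)=e^{-\tau/2}v(e^{-\tau/2}y,-e^{-\tau})$. Since $i_y\Sigma=0$, we have $y\cdot\partial u+u=i_ydu+d(i_yu)$. Hence
\begin{equation}\label{linsim}
\partial_\tau u=Lu-\tfrac12d(i_yu).
\end{equation}

\begin{lemma}\label{liouville}
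Let $u$ solve \eqref{linsim} in the sense of distributions, and be weakly continuous in $\tau$ with values in $L^2$.
\begin{itemize}
\item[(a)] For every $j$, the quantity $e^{\lambda_j\tau}(u(\tau),\varphi_j)$ is constant.
\item[(b)] Suppose that $u$ is continuous on $\R^n\times\R$ and $|u|\le e^{\mu\tau}(1+|y|)^N$, where $\mu>0$ and $-\mu$ is not an eigenvalue. Then $u=0$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\psi\in C_0^\infty$ we have $\frac d{d\tau}(u,\psi)=(u,L\psi)-\frac12(i_yu,\delta\psi)$. Take $\psi=\chi(y/R)\varphi_j$, with $\chi$ a cutoff function. As $R\to\infty$, we have $L\psi\to L\varphi_j$ and $|y|\,\delta\psi\to0$ in $L^2$. This proves (a).

In (b), letting $\tau\to+\infty$ or $\tau\to-\infty$ in (a) gives $(u,\varphi_j)=0$ for all $j$. So $u(\tau)\perp\cH$. Since $L\psi\in\cH$ by \eqref{Ld}, the equation reduces to $\partial_\tau u=-\frac12d(i_yu)$. Then $\zeta=i_yu$ satisfies $\partial_\tau\zeta+\frac12y\cdot\partial\zeta=0$, so
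$$\zeta(y,\tau)=\zeta(e^{-(\tau-\tau')/2}y,\tau').$$
Letting $\tau'\to-\infty$ gives $\zeta=0$. Thus $u$ does not depend on $\tau$, and it vanishes.
\end{proof}

\section{Comparison of two Type-I flows}

Let $A$ be a flow for the metric $g$. Let $B$ be a flow on $E$ for a metric $\tilde g$ in a fixed small $C^\infty$-bounded neighbourhood of $g$, and put $h=\|\tilde g-g\|_{C^2}$. The \emph{difference} of $B$ and $A$ is the triple
$$W=(w,X,Z)=(B-A,\ F_B-F_A,\ J_B-J_A).$$
We measure it at scale $\sigma$ by $|W|_\sigma=\sigma|w|+\sigma^2|X|+\sigma^3|Z|$. To a solution $v$ of \eqref{lin} we attach in the same way the triple $(v,d_Av,\partial_tv)$, with $h=0$.

\begin{lemma}\label{short}
Let $\sigma\le r_0$ and $0\le t_2-t_1\le3\sigma^2$. Suppose that both flows satisfy $\sigma^{2+j}|\nabla^jF|\le\Lambda$ for $j\le3$ on $M\times[t_1,t_2]$. Then there is $C_0$, depending only on $\Lambda$ and $(M,g)$, such that
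$$|W|_\sigma(x,t_2)\le C_0\Big(\sup_{x'\in M}e^{-d(x,x')/\sigma}|W|_\sigma(x',t_1)+h\Big).$$
The same holds for solutions of \eqref{lin}.
\end{lemma}

\begin{proof}
Rescale so that $\sigma=1$; this does not increase $h$. For any tensor $U$, with both Laplacians taken with respect to $g$,
$$\Delta_BU-\Delta_AU=\dv_A(w*U)+w*\nabla_BU.$$
Apply this to $U=F_B$ and $U=J_B$, and subtract the equations \eqref{evol}. We get
\begin{equation}\label{system}
\partial_tw=Z,\qquad(\partial_t-\Delta_A)(X,Z)=\dv_Af_1+f_0,\qquad|f_0|+|f_1|\le C(|W|_1+h).
\end{equation}
Note that no bound on $w$ is needed here. Differentiating in a family of flows gives \eqref{system} in the linear case too.

On any unit ball use a radial gauge for $A(t_1)$. Then the coefficients of $A(t)$ and their first derivatives are bounded. After multiplication by a cutoff function, each component of $(X,Z)$ solves a scalar heat equation whose right hand side has the form in \eqref{system}. The gradient of the heat kernel has $L^1$ norm at most $Ct^{-1/2}$. By Duhamel's formula, $m(t)=\sup_{x'}e^{-d(x,x')}|W|_1(x',t)$ therefore satisfies
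$$m(t)\le Cm(s)+C(t-s)^{1/2}\big(\sup\nolimits_{[s,t]}m+h\big),\qquad 0\le t-s\le1.$$
We absorb the supremum on short intervals and iterate.
\end{proof}

Fix integers $K$ and $l$. Let $\cZ=\cZ_{K,l}$ be the set of $z=(a,p,T)$ such that $T=T(a)<\infty$, the flow $A_a$ satisfies $(T-t)|F|\le K$, and $p=(p_1,\dots,p_l)$ consists of distinct points. We give $\cZ$ the topology induced by
$$z\longmapsto\big(a,p,T,\Theta(p_1),\dots,\Theta(p_l)\big)\in\cA\times M^l\times\R\times\R^l .$$
It has a countable base. The densities are included on purpose: convergence in $\cZ$ implies their convergence.

From now until Proposition \ref{cone} we fix $z\in\cZ$ such that all $p_\alpha$ are tame singular points, and write $A=A_a$. We choose $\mu>0$ so that all negative eigenvalues of the tangent solitons at these points are at most $-2\mu$.

For $z'=(a',p',T')\in\cZ$ near $z$, choose an automorphism $\Xi$ of $E$ whose base map is, in normal coordinates near each $p_\alpha$, the translation taking $p_\alpha$ to $p'_\alpha$. Using cutoff functions and local trivializations, we make $\Xi$ depend smoothly on $p'$ and equal the identity for $p'=p$. Put
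$$B(t)=\Xi^*A_{a'}(t+T'-T),\qquad T/2\le t<T.$$
This is a flow for the pulled back metric, and $h\le Cd(p,p')$. Let $W=W(z')$ be the difference of $B$ and $A$. We set
$$\sigma=\sqrt{T-t},\quad\tau=-\log(T-t),\quad\rho=1+\sigma^{-1}\min_\alpha d(x,p_\alpha),\quad\|W\|_\tau=\sup_M\rho^{-N}|W|_\sigma .$$

The derivative estimates give $\sigma^{2+j}|\nabla^jF|\le C_j$ for both flows. Integrating $\partial_tw=Z$, we see that $|W|_\sigma\le C$ uniformly for $z'$ near $z$. Lemma \ref{short} applies for large $\tau$, with a constant $C_0$ that does not depend on $N$. We fix $N\geq3$ with $C_0(2/3)^N\le1/4$. The lemma then gives
\begin{align}
\|W\|_{\tau'}&\le C(\|W\|_\tau+h)&&\text{for }\tau\le\tau'\le\tau+\log4,\label{step}\\
\rho^{-N}|W|_\sigma(x,t)&\le\tfrac14\|W\|_{\tau-\log4}+C_0h&&\text{where }\rho(x,t)\geq N.\label{tail}
\end{align}
To see \eqref{tail}, let $\rho=\rho(x,t)$ and $d(x,x')=r\sigma$. At the earlier time the scale is $2\sigma$, so the weight at $x'$ is at most $(\rho+1+r)/2$. For $\rho\geq N$ we have
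$$e^{-r}\Big(\frac{\rho+1+r}2\Big)^N\le\Big(\frac{\rho+1}2\Big)^N\le\Big(\frac{2\rho}3\Big)^N.$$

\begin{proposition}\label{growth}
There are constants $C_1,\tau_0$ and a neighbourhood of $z$ in $\cZ$ such that, for $z'$ in this neighbourhood and $\tau_0\le\tau_1\le\tau_2$,
$$\|W\|_{\tau_2}\le C_1e^{\mu(\tau_2-\tau_1)}(\|W\|_{\tau_1}+h).$$
\end{proposition}

\begin{proof}
Suppose not. Then there are $z_i\to z$ and $\tau_i'\to\infty$ such that $W_i=W(z_i)$ satisfies
$$\sup_{\tau\geq\tau_i'}e^{-\mu(\tau-\tau_i')}\|W_i\|_\tau>i\,(\|W_i\|_{\tau_i'}+h_i).$$
Since $\|W_i\|_\tau$ is bounded, the supremum is attained at some $\tau_i$. By \eqref{step}, $\tau_i-\tau_i'\to\infty$. The numbers $\eps_i=\|W_i\|_{\tau_i}$ are positive and bounded, and we may assume $\eps_i\to\eps\geq0$. We have
\begin{equation}\label{back}
\|W_i\|_\tau\le\eps_ie^{\mu(\tau-\tau_i)}\quad(\tau\geq\tau_i'),\qquad h_i\le\eps_i/i.
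\end{equation}
By \eqref{tail}, for large $i$ the supremum defining $\eps_i$ is attained where $\rho\le N$. We may assume that this is always near the same point $p_\alpha$.

\medskip
Step 1. We extract a non-zero limit. Rescale about $(p_\alpha,T)$ by $e^{-\tau_i/2}$, using the radial gauge of $A$ for both flows. Along a subsequence, the rescalings of $A$ converge to $\Sigma(y,s)$ for a tangent soliton $\Sigma$. Denote the rescaled difference again by $W_i$. By \eqref{back},
\begin{equation}\label{back2}
\eps_i^{-1}|W_i|_{\sqrt{|s|}}\le|s|^{-\mu}\big(1+|y|/\sqrt{|s|}\big)^N
\end{equation}
on domains which exhaust $\R^n\times(-\infty,0)$. By \eqref{system} and the interior H\"older estimate for equations in divergence form, $X_i/\eps_i$ and $Z_i/\eps_i$ are locally equicontinuous. Moreover,
$$w_i(y,s)=w_i(y,s_0)+\int_{s_0}^sZ_i(y,s')\,ds'.$$
On compact sets the first term is at most $C\eps_i|s_0|^{-1/2-\mu}$, and $|s_0|$ may be taken arbitrarily large. So $w_i/\eps_i$ is locally equicontinuous as well.

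Hence a subsequence of $W_i/\eps_i$ converges locally uniformly to a triple $(v,X,Z)$, which is not zero at $s=-1$. In the sense of distributions,
$$\partial_sv=Z,\qquad X=d_{\Sigma(s)}v+\eps\,v\wedge v.$$
Thus $v\neq0$. The function $u(y,\tau)=e^{-\tau/2}v(e^{-\tau/2}y,-e^{-\tau})$ satisfies $|u|\le e^{\mu\tau}(1+|y|)^N$ by \eqref{back2}.

\medskip
Step 2. Suppose $\eps=0$. We have $(Z_i)_j=-(d_A^*X_i)_j+[(w_i)_k,(F_{B_i})_{kj}]+O(h_i)$, and $F_{B_i}$ converges to the curvature of $\Sigma(s)$. So $v$ solves \eqref{lin}, and $u$ solves \eqref{linsim}. Lemma \ref{liouville}(b) gives $u=0$, a contradiction.

\medskip
Step 3. Suppose $\eps>0$. Let $\Phi_i,D_i,\Theta_i$ be the quantities of Section 2 for the flow of $z_i$, centered at its $\alpha$-th point and its singular time. For fixed $\sigma$ and large $i$, \eqref{mono} gives
$$2\int_{\tau_i'}^\infty D_i\,d\tau\le\Phi_i(\sigma)-\Theta_i+C\sigma .$$
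Since $z_i\to z$ in $\cZ$, the right hand side converges to $\Phi_{p_\alpha,T}(\sigma)-\Theta(p_\alpha)+C\sigma$. This tends to zero with $\sigma$. Hence the left hand side tends to zero.

It follows that the limits of $J_{B_i}$ and $F_{B_i}$ satisfy $J=i_yF/(2|s|)$. The same relation holds for $\Sigma(s)$. Subtracting and dividing by $\eps$, we obtain
$$\partial_sv=\frac{i_yX}{2|s|}.$$
So $i_yv$ does not depend on $s$. By \eqref{back2} it tends to zero as $s\to-\infty$, and therefore it vanishes. As $i_y\Sigma=0$ too, we get $i_yX=y\cdot\partial v+v$. The last displayed equation now says that $\partial_\tau u=0$. Since $u\to0$ as $\tau\to-\infty$, we again have $u=0$, a contradiction.
\end{proof}

\section{Generic singularities and F-stability}

For $\theta\in\Omega^1$, let $v^\theta$ be the solution of \eqref{lin} along $A$ with $v^\theta(0)=\theta$, and let $V^\theta$ be its triple. Uniqueness of $v^\theta$ follows from the $L^2$ energy estimate.

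\begin{lemma}\label{dense}
For each $t_1<T$, the set $\{v^\theta(t_1):\theta\in\Omega^1\}$ is dense in $\Omega^1$.
\end{lemma}

\begin{proof}
Consider the parabolic system
$$\partial_t\tilde v=-(d_A^*d_A+d_Ad_A^*)\tilde v-\cR(\tilde v).$$
Suppose that a distribution annihilates $\tilde v(t_1)$ for all smooth solutions $\tilde v$ on $[0,t_1]$. The solution of the adjoint system with this final value is smooth for $t<t_1$ and vanishes at $t=0$. By backward uniqueness \cite{LM} it vanishes identically. So the forms $\tilde v(t_1)$ are dense.

Given $\tilde v$, define $\xi$ by $\partial_t\xi=d_A^*\tilde v$ and $\xi(t_1)=0$. We have $(d_A^*d_A+\cR)d_A\xi=-[J,\xi]$ and $\partial_t(d_A\xi)=d_A\partial_t\xi+[J,\xi]$. Therefore $\tilde v+d_A\xi$ solves \eqref{lin}, and it equals $\tilde v$ at time $t_1$.
\end{proof}

Fix once and for all a countable dense subset $\{\theta_m\}$ of $\Omega^1$. For a finite dimensional subspace $P\subset\Omega^1$, let $\pi_P$ be the $L^2(M)$-orthogonal projection onto $P$.

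\begin{proposition}\label{cone}
Let $k=\sum_\alpha\ind(p_\alpha)$. There are a $k$-dimensional space $P$ spanned by $k$ of the $\theta_m$, an integer $C$, and a neighbourhood of $z$ in $\cZ$ on which
\begin{equation}\label{lip}
\|\pi_P(a'-a)\|_{C^2}\le C\big(\|(1-\pi_P)(a'-a)\|_{C^2}+d(p,p')+|T-T'|\big).
\end{equation}
\end{proposition}

\begin{proof}
Step 1. We find $P$ and $\tau_0\le\tau_1<\tau_2$ such that
\begin{equation}\label{expand}
\|V^\theta\|_{\tau_2}>C_1e^{\mu(\tau_2-\tau_1)}\|V^\theta\|_{\tau_1}\qquad\text{for all }\theta\in P\setminus\{0\}.
\end{equation}
Choose $\tau^{(i)}\to\infty$ along which the rescalings converge at each $p_\alpha$ to a tangent soliton $\Sigma_\alpha$. List the orthonormal eigenfields with negative eigenvalue of all the $\Sigma_\alpha$ as $\varphi_1,\dots,\varphi_k$. Choose $\psi_b\in C_0^\infty$ with $(\psi_b,\varphi_{b'})=\delta_{bb'}$ whenever $b$ and $b'$ belong to the same $\Sigma_\alpha$. By undoing the rescaling, we regard $\psi_b$ as a form on $M$ supported near the corresponding $p_\alpha$.

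For a unit vector $c\in\R^k$, let $V_{i,c}$ be the triple of the solution of \eqref{lin} which equals $\sum c_b\psi_b$ at time $\tau^{(i)}$. Then $\|V_{i,c}\|_{\tau^{(i)}}\le C_2$. Fix $\ell>0$. By \eqref{step}, the norms $\|V_{i,c}\|_\tau$ are bounded for $\tau^{(i)}\le\tau\le\tau^{(i)}+\ell$, uniformly in $i$ and $c$. So the rescaled solutions are locally bounded and Lipschitz in time.

Along any subsequence on which $c$ converges, they subconverge weakly at each $p_\alpha$ to a solution $u$ of \eqref{linsim} on $[0,\ell]$. Lemma \ref{liouville}(a) gives $(u(\ell),\varphi_b)=e^{-\lambda_b\ell}c_b$, and $-\lambda_b\geq2\mu$. By Bessel's inequality,
$$\liminf_{i\to\infty}\ \min_{|c|=1}\|V_{i,c}\|_{\tau^{(i)}+\ell}\geq C_3^{-1}e^{2\mu\ell},$$
where $C_3$ depends only on $l$ and $\int(1+|y|)^{2N}\Gamma$.

Choose $\ell$ with $e^{\mu\ell}>2C_1C_2C_3$, and then $i$ large. Put $\tau_1=\tau^{(i)}$ and $\tau_2=\tau_1+\ell$. The inequality \eqref{expand} then holds for all the $V_{i,c}$. It is an open condition on the $k$ forms prescribed at time $\tau_1$. By Lemma \ref{dense}, we may replace them by the values of $k$ of the solutions $v^{\theta_m}$. The strict inequality forces these $\theta_m$ to be linearly independent.

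\medskip
Step 2. Suppose that \eqref{lip} fails for this $P$. Then there are $z_i=(a_i,p^{(i)},T_i)\to z$ such that $\vartheta_i=\pi_P(a_i-a)$ has norm $\beta_i=\|\vartheta_i\|_{C^2}>0$, and
$$\|a_i-a-\vartheta_i\|_{C^2}+d(p,p^{(i)})+|T-T_i|=o(\beta_i).$$
We have $\beta_i\to0$, and we may assume $\vartheta_i/\beta_i\to\theta\in P\setminus\{0\}$.

On a fixed compact subinterval of $[0,T)$, all the flows involved are bounded in $C^\infty$. On such an interval, $W(z_i)$ is the sum of three differences.
\begin{itemize}
\item The difference of $B_i$ and $A_{a_i}$ is $O(d(p,p^{(i)})+|T-T_i|)=o(\beta_i)$.
\item The difference of $A_{a_i}$ and $A_{a+\vartheta_i}$ is $o(\beta_i)$, by iterating Lemma \ref{short} at a fixed scale.
\item The difference of $A_{a+\vartheta_i}$ and $A$ is $\beta_iV^\theta+o(\beta_i)$, by smooth dependence on parameters in $P$.
\end{itemize}
Also $h_i=o(\beta_i)$. We divide the estimate of Proposition \ref{growth} by $\beta_i$ and let $i\to\infty$. The result contradicts \eqref{expand}.
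\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
Fix $K$, $l$ and $k>j+ln+1$. Consider the points $z\in\cZ_{K,l}$ whose $p_\alpha$ are tame singular points of total index $k$. Fix also a space $P$ spanned by $k$ of the $\theta_m$, an integer $C$, and a member $U$ of a countable base of $\cZ_{K,l}$. Let $Y$ be the set of those $z$ under consideration which lie in $U$, have $T\le C$, and satisfy \eqref{lip} for all $z'\in U$. There are countably many such sets $Y$. By Proposition \ref{cone} they cover all the points under consideration.

Any two points of $Y$ satisfy \eqref{lip}. Hence so do any two points of its closure $\overline Y$ in $\cA\times M^l\times[0,C]$. The projection $\mathcal B$ of $\overline Y$ to $\cA$ is closed, since the other factor is compact. So the smooth maps $\gamma$ which avoid $\mathcal B$ form an open set.

Now fix any $\gamma$. Suppose that $(\gamma(s)+\theta,p,T)$ and $(\gamma(s')+\theta',p',T')$ lie in $\overline Y$, with $\theta,\theta'\in P$. Then \eqref{lip} gives
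$$\|\theta-\theta'\|_{C^2}\le C'\big(|s-s'|+d(p,p')+|T-T'|\big).$$
So the set of $\theta\in P$ for which $\gamma+\theta$ meets $\mathcal B$ is a Lipschitz image of a subset of $[0,1]^j\times M^l\times[0,C]$. This space has dimension $j+ln+1<k=\dim P$. The set therefore has Lebesgue measure zero in $P$, and the maps avoiding $\mathcal B$ are dense.

A generic $\gamma$ thus avoids all the countably many sets $\mathcal B$. For such $\gamma$ we have $\sum\ind(p_\alpha)\le j+ln+1$, which is the required inequality.

For the last statement take $\theta=\sum c_mg_m\theta_m$. Here the $g_m$ are independent standard normal variables, and $c_m>0$ decreases so fast that the series converges almost surely in $C^\infty$. Condition on all $g_m$ except the $k$ which correspond to $P$. The measure zero statement shows that $\gamma+\theta$ avoids $\mathcal B$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
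Take $j=0$ in Theorem \ref{families}. By Lemma \ref{index}, each term of the sum is at least one. So there is at most one tame point, and its index is $n+1$. The rest follows from Lemma \ref{index}.
\end{proof}

\section{Conical singular points}

In this section we prove the following.

\begin{proposition}\label{unique}
At a conical singular point of a Type-I flow, the tangent soliton is unique up to a constant gauge transformation.
\end{proposition}

Let $\jy=(1+|y|^2)^{1/2}$. Let $C^k_*$ be the space of $C^k$ fields with $\jy^{1/2}\partial^jf$ bounded for $j\le k$. Let $\cY$ be the space of bounded $\mathfrak g$-valued functions $\xi$ with $\partial\xi\in C^1_*$. In the next two lemmas $\Sigma$ is a soliton in radial gauge with
\begin{equation}\label{decay}
|\partial^j\Sigma|\le C_j\jy^{-3/4}\qquad(j\geq0),
\end{equation}
and we use the notation of Section 3.

Fix a non-zero function $\chi\geq0$ in $C_0^\infty$. Let $\pi_0\xi=\int\chi\xi\,\Gamma$, and let $\pi\xi$ be the projection of $\pi_0\xi$ onto $\{\eta\in\mathfrak g:[\Sigma,\eta]=0\}$. Since the gauge is radial, this subspace is the space of parallel sections.

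\begin{lemma}\label{fredholm}
\begin{itemize}
\item[(a)] There are $\psi_1,\dots,\psi_q\in C_0^\infty$ such that $\cL_1=-\cL+\sum_b(\cdot,\psi_b)\psi_b$ is coercive on $H^1$ and has a bounded inverse $C^0_*\to C^1_*$.
\item[(b)] The operator $\delta d+\chi\pi$ has a bounded inverse $C^1_*\to\cY$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cO=-\sum\partial_i^2+\frac12y\cdot\partial$, acting on components. Its semigroup is given by Mehler's formula
$$\cP_tf(y)=\int f\big(e^{-t/2}y+\sqrt{1-e^{-t}}\,y'\big)\Gamma(y')\,dy'.$$
The formula shows that
$$\|\cP_tf\|_{C^k_*}\le Ce^{t/4}\|f\|_{C^k_*},\qquad\|\partial\cP_tf\|_{C^k_*}\le C(1+t^{-1/2})e^{-t/4}\|f\|_{C^k_*}.$$
So $(\cO+\frac12)^{-1}=\int_0^\infty e^{-t/2}\cP_t\,dt$ is bounded from $C^0_*$ to $C^1_*$. If $f\in C^1_*$ has Gaussian mean zero, the formula also gives
$$|\cP_tf(y)|\le C\|f\|_{C^1_*}\min\big\{\langle e^{-t/2}y\rangle^{-1/2},\ e^{-t/2}\jy\big\}.$$
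The integral of the right hand side over $t>0$ is bounded uniformly in $y$. Thus $\int_0^\infty\cP_tf\,dt\in\cY$. It follows that $\cO+\chi\pi_0$ has a bounded inverse $C^1_*\to\cY$.

Choose the $\psi_b$ close in $L^2$ to large multiples of the eigenfields of $\cL$ with non-positive eigenvalue. Then $\cL_1$ is coercive, and hence injective on $C^1_*\subset H^1$. The operator in (b) is injective on $\cY$, because its quadratic form is $\|d\xi\|^2+|\pi\xi|^2$.

Since $i_y\Sigma=0$, these two operators differ from $\cO+\frac12$ and $\cO+\chi\pi_0$ by a finite rank term and a first order operator whose coefficients obey \eqref{decay}. We claim that the difference, followed by the inverse of the model operator, is compact on $C^1_*$, respectively on $\cY$. By \eqref{decay} we may cut off the coefficients, with an error of small norm. The part $t<\epsilon$ of the integrals above has norm $O(\epsilon^{1/2})$. The remaining part factors through $\cP_\epsilon$, which maps bounded families supported in a fixed ball to precompact subsets of each $C^k_*$. This proves the claim, and the lemma follows from the Fredholm alternative.
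\end{proof}

For a connection $A$ on $\R^n$, put $S(A)=d_A^*F_A+\frac12i_yF_A$. This is half the gradient of $\cF$.

\begin{lemma}\label{loj}
There are $\epsilon,C>0$ and $\nu\in(0,\frac12]$ such that every smooth connection $A$ in radial gauge with $\|A-\Sigma\|_{C^2_*}<\epsilon$ satisfies
$$|\cF(A)-\cF(\Sigma)|^{1-\nu}\le C\|S(A)\|.$$
\end{lemma}

\begin{proof}
Step 1. We fix the gauge. Let $\omega=A-\Sigma$ and $\Psi_\xi=(1-e^{-\operatorname{ad}\xi})/\operatorname{ad}\xi$. The gauge transformation $e^\xi$ takes $A$ to $\Sigma+b$, where
$$b=\Psi_\xi\,d\xi+e^{-\xi}\omega e^\xi.$$
Because $i_y\omega=0$, we can write
$$\Psi_\xi^{-1}\delta b=\delta d\xi-\mathcal N(\xi,\omega).$$
Here $\mathcal N$ is a sum of terms $d\xi*d\xi$, $\omega*d\xi$ and $\nabla\omega$, whose coefficients are smooth functions of $\xi$ alone. So $\mathcal N$ is a smooth map from a neighbourhood of zero in $\cY\times C^2_*$ to $C^1_*$. It vanishes at the origin, together with its derivative in $\xi$.

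By Lemma \ref{fredholm}(b) and the implicit function theorem, the equation $(\delta d+\chi\pi)\xi=\mathcal N(\xi,\omega)$ has a small solution $\xi\in\cY$. It is smooth by elliptic regularity. Then $\delta b=-\chi\Psi_\xi\eta$, where $\eta=\pi\xi$ is parallel. Pairing with $\eta$ gives $\int\chi\langle\Psi_\xi\eta,\eta\rangle\Gamma=0$. As $\Psi_\xi$ is close to the identity, $\eta=0$. Thus $\delta b=0$, and $b$ is small in $C^1_*$. By gauge invariance it suffices to prove the inequality for $\Sigma+b$. We write $S=S(\Sigma+b)$ and may assume $\|S\|\le1$.

\medskip
Step 2. We reduce to finite dimensions. For any $b$,
$$S(\Sigma+b)+d_{\Sigma+b}\,\delta b=-\cL b+\mathcal Q(b),\qquad\mathcal Q(b)=b*\nabla b+b*b*b.$$
The coefficients of $\mathcal Q$ are constant, because the two terms $\pm\frac12[i_yb,b]$ cancel. By Lemma \ref{fredholm}(a), for small $c\in\R^q$ the equation
$$\cL_1b(c)+\mathcal Q(b(c))=\sum c_j\psi_j$$
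has a small solution $b(c)\in C^1_*$. It is analytic in $c$, and $b(0)=0$.

For the form $b$ of Step 1, take $c_j=(b,\psi_j)$. Then
$$\cL_1(b-b(c))+\mathcal Q(b)-\mathcal Q(b(c))=S.$$
On small balls of $C^1_*$, the map $\mathcal Q$ has small Lipschitz constant from $H^1$ to $L^2$. Coercivity therefore gives $\|b-b(c)\|_{H^1}\le C\|S\|$.

On bounded subsets of $C^1_*$, the differential of $\cF$ is Lipschitz from $H^1$ to its dual. Along the segment from $b$ to $b(c)$ it thus has norm at most $C\|S\|$. So the analytic function $\phi(c)=\cF(\Sigma+b(c))$ satisfies
$$|\cF(\Sigma+b)-\phi(c)|\le C\|S\|^2,\qquad|\nabla\phi(c)|\le C\|S\|.$$
The \L ojasiewicz inequality $|\phi(c)-\phi(0)|^{1-\nu}\le C|\nabla\phi(c)|$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unique}]
Let $p$ be conical, and write $\Phi=\Phi_{p,T}$ and $D=D_{p,T}$. By the derivative estimates, the rescaling of $A(T-\sigma^2)$ satisfies $|\nabla^jF|\le C_j\jy^{-2-j}$ for $|y|\le c/\sigma$. By \eqref{radial} and induction on $j$, its coefficients in radial gauge satisfy $|\partial^jA|\le C_{j,\epsilon}\jy^{-1-j+\epsilon}$ for each $\epsilon>0$.

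Multiply these coefficients by a cutoff function at radius $\sigma^{-1/2}$. We obtain connections $A_\tau$ on $\R^n$, in radial gauge, which satisfy \eqref{decay} uniformly. So they are precompact in $C^2_*$. Their limit points as $\tau\to\infty$ are the tangent solitons, and on these $\cF=\Theta(p)$.

The rescaled metric differs from the Euclidean one by $O(\sigma^2|y|^2)$, and its first derivatives are $O(\sigma^2|y|)$. Hence
$$|\cF(A_\tau)-\Phi|\le C\sigma^2,\qquad\|S(A_\tau)\|\le C(D^{1/2}+\sigma^2).$$
Cover the compact set of limit points by finitely many neighbourhoods from Lemma \ref{loj}. For large $\tau$ and some $\nu\in(0,\frac12]$, we get $|\Phi-\Theta(p)|^{1-\nu}\le C(D^{1/2}+\sigma)$.

Let $e(\tau)=\Phi-\Theta(p)+C'\sigma$, with $C'$ large. By \eqref{mono}, $-e'\geq D+\sigma$. Since $e\to0$, it is positive. Also $e^{1-\nu}\le C(D+\sigma)^{1/2}$. Therefore $-(e^\nu)'\geq c\,D^{1/2}$, and
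$$\int^\infty D^{1/2}\,d\tau<\infty.$$

In a fixed trivialization, the rescaled connection $\hat A_j=\sigma A_j(\sigma y,T-\sigma^2)$ satisfies
$$\partial_\tau\hat A=\big(J_{\hat A}-\tfrac12i_yF_{\hat A}\big)-\tfrac12d_{\hat A}(i_y\hat A).$$
The last term is removed by a $\tau$-dependent gauge transformation, found by solving an ordinary differential equation at each $y$. In the new gauge, $\|\partial_\tau\hat A\|_{L^2(B_R)}\le C_RD^{1/2}$. So $\hat A$ converges in $L^2(B_R)$.

Let $\Sigma$ and $\Sigma'$ be the limits along $\tau_i$ and $\tau_i'$. We have shown that there are gauge transformations $g_i$ with $g_i^*A_{\tau_i}-A_{\tau_i'}\to0$ in $L^2(B_R)$. They are bounded in $W^{1,2}(B_R)$, and a limit $g_\infty$ satisfies $g_\infty^*\Sigma=\Sigma'$ on $B_R$. By this equation $g_\infty$ is smooth. As both gauges are radial, it is constant. Now let $R\to\infty$ and use the compactness of $G$.
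\end{proof}

\section{Dimension five}

In this section $n=5$. We prove the following statement, which holds for every initial connection.

\begin{proposition}\label{typeone}
Suppose that $T<\infty$, and that the flow is of Type-I or $\Theta(x)<1$ for all $x\in M$. Then the flow is of Type-I, and every singular point is conical.
\end{proposition}

We use two known results.

(A) The gap theorem of Gursky, Kelleher and Streets \cite{GKS}. For a Yang-Mills connection on the round $S^4$ with structure group in $SO(r)$, each of $\int|F^+|^2$ and $\int|F^-|^2$ is either zero or at least $16\pi^2$. This is the energy of the basic instanton. By removal of singularities \cite{U}, a non-flat Yang-Mills connection on $\R^4$ therefore has energy at least $16\pi^2$.

(B) Tian's compactness theorem \cite{T}, see also \cite{NV}. Let $A_i$ be smooth Yang-Mills connections on $\R^5$ such that $|F_i|^2dy$ converges to a Radon measure $\mathfrak m$. A subsequence converges smoothly, modulo gauge, away from the closed set
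$$\mathcal S=\{y:\liminf_{r\to0}r^{-1}\mathfrak m(B_r(y))>0\}.$$
Moreover $\mathfrak m$ dominates a multiple of length measure on $\mathcal S$, whose density at almost every point is at least the energy of some non-flat Yang-Mills connection on $\R^4$.

\begin{lemma}\label{static}
A smooth Yang-Mills connection $A$ on $\R^5$ with $\lambda(A)<1$ is flat.
\end{lemma}

\begin{proof}
The entropy bound gives $\int_{B_r(y)}|F|^2\le Cr$. Let $A_i$ be rescalings of $A$ by factors tending to infinity, with limit measure $\mathfrak m$. All Gaussian integrals of $\mathfrak m$ are at most $\lambda(A)$. For $\phi\in C_0^\infty$, the Yang-Mills equation gives
$$\int(\phi+y\cdot\nabla\phi)|F_i|^2=2\int\langle i_yF_i,i_{\nabla\phi}F_i\rangle .$$
With radial $\phi$ this is Price's monotonicity formula. It shows that $r^{-1}\int_{B_r}|F|^2$ is non-decreasing and that $i_yF_i\to0$ in $L^2_{loc}$. With general $\phi$ it then shows that $\mathfrak m$ is homogeneous of degree one. So $\mathcal S$ is a cone.

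Suppose that $\mathcal S$ contains a ray. By (A) and (B), $\mathfrak m$ is at least $16\pi^2$ times length measure on it. The Gaussian integrals centered far along the ray then have lower limit at least
$$16\pi^2(4\pi)^{-5/2}\int_\R e^{-r^2/4}dr=1,$$
a contradiction.

Hence $\mathcal S\subset\{0\}$. The limit is a cone over a Yang-Mills connection on $S^4$, and the bundle is trivial because it is a smooth limit of trivial bundles. If $\mathcal E$ is the energy of this connection, the cone has Gaussian integral $\mathcal E/32\pi^2$ at the origin. So $\mathcal E<32\pi^2$. On a trivial bundle $\int|F^+|^2=\int|F^-|^2=\mathcal E/2$, and (A) gives $\mathcal E=0$. Thus $\mathfrak m=0$, and $A$ is flat by monotonicity.
\end{proof}

The selection of times in the next proof follows Lin and Wang \cite{LW}; compare also \cite{KS2}.

\begin{lemma}\label{smooth}
Under the hypothesis of Proposition \ref{typeone}, let $A_i$ be rescalings of the flow about points $(x_i,T)$ by factors tending to zero. Suppose that $J_i-i_yF_i/(2|s|)\to0$ in $L^2_{loc}(\R^5\times(-\infty,0))$. Then the curvatures $F_i$ are locally uniformly bounded on $\R^5\times(-\infty,0)$.
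\end{lemma}

\begin{proof}
This is clear for a Type-I flow, so assume $\Theta<1$ on $M$. For each $x$ there is $\sigma_x$ with $\Phi_{x,T}(\sigma_x)+C\sigma_x<1$, where $C$ is large compared with the constant in \eqref{mono}. We use continuity in the center, \eqref{mono}, and the compactness of $M$. They give $\Theta_1<1$ such that $\Phi_{x,t}(\sigma)\le\Theta_1$ for all $x$, all $t\le T$ near $T$, and all small $\sigma$.

Fix $R>2$, and let $f_i(s)=\int_{B_{R+2}}|J_i-i_yF_i/(2|s|)|^2$. Call $s\in[-R,-1/R]$ \emph{good} if $\int_{s-r^2}^sf_i\le r^2$ for all $r\le1$. By the maximal inequality, the measure of the set of other times in this interval tends to zero. Let $\varrho_i(y,s)$ be the largest $r\le1$ such that $|F_i|\le r^{-2}$ on $Q_r(y,s)$.

We claim that $\varrho_i\geq c>0$ on $B_R$ at all good times. Otherwise, along a subsequence of good times $s_i$, let $y_i$ maximize $(R+1-|y|)/\varrho_i(y,s_i)$ over $B_{R+1}$. Then $r_i=\varrho_i(y_i,s_i)\to0$, and $\varrho_i(\cdot,s_i)\geq r_i/2$ on $B_{R_ir_i}(y_i)$ for some $R_i\to\infty$.

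Rescale about $(y_i,s_i)$ by $r_i$. The new flows have $|F|\le4$ on $B_{R_i}\times(-\frac14,0]$. Since $s_i$ is good, \eqref{morrey} shows that for each fixed $R'$ they satisfy
$$\iint_{Q_{R'}(0,0)}|J|^2\le C(R,R')\,r_i^{-1}(r_i^2+r_i^3)\longrightarrow0.$$
So they subconverge on $\R^5\times(-\frac14,0]$ to a static Yang-Mills connection with entropy at most $\Theta_1$. It is flat by Lemma \ref{static}.

For $\phi\in C_0^\infty$ we have the local energy identity
$$\frac d{ds}\int\phi|F|^2=-2\int\phi|J|^2-2\int\langle i_{\nabla\phi}F,J\rangle .$$
It follows that the energy of the new flows on any ball tends to zero, uniformly on compact subintervals of $(-\infty,0]$. Hence their Gaussian integrals at time $-100$, with centers in $Q_4(0,0)$, tend to zero. By \eqref{mono} and Lemma \ref{epsreg}, their curvature is bounded on $Q_2(0,0)$. By the derivative estimates it then tends to zero on $Q_{3/2}(0,0)$. This contradicts $\varrho_i(y_i,s_i)=r_i$ and proves the claim.

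Now let $y\in B_{R-1}$ and $s\in[-R+1,-1/R]$, and let $\kappa>0$ be small in terms of $c$. For large $i$ there is a good time in $[s-2\kappa^2,s-\kappa^2]$. At that time $|F_i|\le c^{-2}$ on $B_R$. By \eqref{morrey}, the Gaussian integrals at that time with centers in $Q_{\kappa/2}(y,s)$ are less than $\eps_0/2$. So \eqref{mono} and Lemma \ref{epsreg} give $|F_i|(y,s)\le C\kappa^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeone}]
We show that $(d(x,p)^2+T-t)|F|(x,t)$ is bounded for $x$ near any given $p\in M$. The Type-I bound then follows by compactness. Suppose instead that
$$(x_i,t_i)\to(p,T),\qquad\sigma_i^2|F|(x_i,t_i)\to\infty,\qquad\text{where }\sigma_i^2=d(x_i,p)^2+T-t_i.$$
Rescale about $(p,T)$ by $\sigma_i$. By \eqref{mono} and Lemma \ref{smooth}, a subsequence converges smoothly for $s<0$ to the flow $\Sigma(y,s)$ of a smooth soliton. The points $(x_i,t_i)$ subconverge to some $(y_0,s_0)$ with $|y_0|^2+|s_0|=1$. The convergence cannot be smooth there, so $s_0=0$ and $|y_0|=1$.

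Rescale $\Sigma(y,s)$ about $(y_0,0)$ by factors $\kappa\to0$, and denote the new quantities by primes. The flow $\Sigma(y,s)$ inherits \eqref{morrey}, and it inherits \eqref{mono} without the error term. Hence $J'-i_{y'}F'/(2|s'|)\to0$ in $L^2_{loc}$. Each of these rescalings is a smooth limit of rescalings of $A$, so Lemma \ref{smooth} applies to a diagonal sequence. We conclude that they subconverge smoothly to the flow of a soliton $\Sigma'$.

The relation $i_yF=2|s|J$ on $\Sigma(y,s)$ becomes
$$i_{y_0}F'=\kappa\big(2|s'|J'-i_{y'}F'\big).$$
So $i_{y_0}F=0$ on $\Sigma'$. Thus $\Sigma'$ descends to $\R^4$, and it is flat by \eqref{poho}.

Consequently there is $\kappa>0$ such that the Gaussian integral of $\Sigma(\cdot,-\kappa^2)$ centered at $(y_0,0)$ is less than $\eps_0/4$. By smooth convergence, there is $\eta\in(0,\kappa/2)$ such that for large $i$ the Gaussian integrals of $A(T-\kappa^2\sigma_i^2)$ with centers in $Q_{\eta\sigma_i}(x_i,t_i)$ are less than $\eps_0/2$. Now \eqref{mono} and Lemma \ref{epsreg} give $\sigma_i^2|F|(x_i,t_i)\le C\eta^{-2}$, a contradiction.
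\end{proof}

\begin{proof}[Proof of Theorem \ref{five}]
Let $a$ lie in the generic set of Theorem \ref{all}. By Proposition \ref{typeone}, the flow is of Type-I and all its singular points are conical. By Proposition \ref{unique}, each of them has a unique tangent soliton, and so is tame. There is at least one singular point, since $T<\infty$ and $M$ is compact. By Theorem \ref{all} there is exactly one. Its tangent soliton is pulled back from an F-stable soliton on $\R^m$ with $5\le m\le n=5$. It is therefore F-stable itself.
\end{proof}

\end{document}
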